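\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,mathtools,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hd}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\J}{\mathcal J}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\Cp}{\mathcal C}
\newcommand{\Pw}{\mathcal P}
\newcommand{\D}{\mathrm D}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\cp}{cap}

\title{Quasistatic cohesive fracture without activation threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{49J45, 49Q20, 74R10}
\keywords{Cohesive fracture, energetic solutions, maximal opening, capillarity barrier}

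\begin{document}
\begin{abstract}
We construct globally stable quasistatic evolutions for antiplane cohesive fracture, in any dimension and with free crack path, for surface densities $g$ that may vanish continuously at zero opening. If openings become irreversible beyond a positive size $\bar s$, we treat every nondecreasing concave $g$ that is not linear on $[0,\bar s]$, including Barenblatt and power laws. If all openings are irreversible, we treat continuous strictly subadditive densities with an activation threshold, which extends a theorem of Crismale and Friedrich, and concave densities that vanish at a slow logarithmic rate. An example with a body force shows that fully irreversible evolutions need not exist for every strictly concave $g$. The main tool is a capillarity barrier that confines oscillation and branching of the approximating cracks.
\end{abstract}
\maketitle

\section{Introduction}

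A cohesive crack stores information on how widely it has been opened in the past. In the theory of energetic solutions \cite{MR}, an evolution with such a memory has to be globally stable at each time and to satisfy an energy balance. When the crack path is unknown, the difficulty is to preserve stability in the limit of time-discrete approximations.

\textbf{The setting -- cohesive energies.} For a scalar displacement $u$ on $\Omega\subset\R^d$ we consider
\[
\int_\Omega|\nabla u|^2\,dx+\int_{J_u}g(|[u]|)\,d\Hd^{d-1},
\]
with the maximal opening as memory variable. Brittle fracture corresponds to a constant $g$ on $(0,\infty)$, and one speaks of an \emph{activation threshold} if $g(0^+)>0$. In Barenblatt's theory \cite{Bar}, $g$ is concave and $g(0^+)=0$. If its slope at the origin is finite, the energy has to be relaxed in $\BV$ \cite{BBB}.

\textbf{State of the art.} For the brittle model of {\sc Francfort} and {\sc Marigo} \cite{FM}, existence was proved in \cite{DT,FL,DFT}. Cohesive evolutions along a prescribed path were constructed in \cite{DZ,CT,CLO}, and {\sc Giacomini} \cite{Gia} derived brittle evolutions from time-discrete cohesive ones in large bodies. {\sc Bonacini}, {\sc Conti}, and {\sc Iurlano} \cite{BCI} treated Barenblatt energies with free cracks in dimension one. They allow general unloading laws, and they record only the openings larger than a fixed $\bar s>0$.

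To our knowledge, the only existence result with free path and $d\ge2$ is due to {\sc Crismale} and {\sc Friedrich} \cite{CF}. They assume that $g$ is bounded and Lipschitz on $(0,\infty)$ and that $g(a)+g(b)\ge g(a+b)+g(0^+)$ with $g(0^+)>0$. The activation threshold is essential to their argument.

\textbf{The present paper.} Theorem \ref{main} gives existence in every dimension in three situations.
\begin{itemize}
\item[(I)] All openings are recorded, and $g$ is strictly subadditive with $g(0^+)>0$. This contains the theorem of \cite{CF}.
\item[(II)] Openings larger than an arbitrary $\bar s>0$ are recorded, as in \cite{BCI}, and $g$ is any concave density that is not linear on $[0,\bar s]$.
\item[(III)] All openings are recorded, as in \cite{CF}, and $g$ is concave with $g(0^+)=0$ but vanishes slowly. This model has no threshold of either kind.
\end{itemize}
One would like to take $\bar s=0$ for every concave $g$. By Theorem \ref{counter} this is impossible once body forces are allowed, even for the relaxed energy. We do not settle the case $\bar s=0$ for the power laws $s^\alpha$, $0<\alpha<1$, nor for Barenblatt laws without body forces.

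\textbf{Proof strategy.} Two ideas come from \cite{CF}. Stability of the limit can fail only through oscillation or branching of the discrete cracks. Moreover, the energy inequality forces the discrete evolution to be almost optimal over coarse time steps, so that a crack is flat and single when it first appears.

In \cite{CF} this structure is propagated by a Gronwall argument, which uses the threshold and the Lipschitz bound. We use a barrier instead. After blow-up, we enclose the defects of the crack in a set and measure this set by the energy of a liquid drop resting on the crack. The contact angle is given by the strict subadditivity of $g$. A cut-and-paste comparison shows that, in each time step, the least energy of an enclosing drop grows only by a multiple of the optimality error of that step. Errors therefore add up without amplification, however the opening varies in time. The construction is modelled on minimizing hulls \cite{HI} and on the capillarity functional \cite[Chapter 19]{Mag}. The barrier then yields a jump transfer in the sense of \cite{FL}. For (III) we also show, by a Lipschitz truncation of a folded displacement, that small openings dissipate little energy.

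\textbf{Outline of the paper.} Section \ref{s2} states the results. Section \ref{s3} introduces the cell problems, and Section \ref{s4} contains the barrier argument. The two theorems are proved in Sections \ref{s5} and \ref{s6}.

\textbf{Notation.} We follow \cite{AFP} for $\BV$ functions and set $[u]=0$ outside $J_u$. We write $\Hd=\Hd^{d-1}$, and $\omega$ is the measure of the unit ball of $\R^{d-1}$. Integrals without a differential are taken with respect to $\Hd$, and relations on hypersurfaces hold up to $\Hd$-null sets. Rectifiable means countably rectifiable. The points where a set $U$ has density $0$ or $1$ form the sets $U^{(0)}$ and $U^{(1)}$.

To avoid time-dependent subsequences, we fix a free ultrafilter on $\mathbb N$ and take all limits in the indices $n,m$ along it, unless stated otherwise. Thus every sequence in a compact metric space converges. ``Almost all $n$'' means all $n$ in some member of the ultrafilter.

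\section{Setting and main results}\label{s2}

Let $\Omega\subset\Omega'\subset\R^d$, $d\ge1$, be bounded Lipschitz domains with $\Omega'\sm\overline\Omega$ Lipschitz, and put $\partial_D\Omega=\Omega'\cap\partial\Omega$. We write $\BV_w$ for the functions in $\BV(\Omega')$ that equal $w$ on $\Omega'\sm\overline\Omega$. The data are a boundary displacement $w$ and a potential $F$ of body forces with
\begin{equation}\label{data}
\begin{gathered}
w\in W^{1,1}(0,T;H^1(\Omega')),\qquad\|w(t)\|_\infty\le M,\\
F\in C^2([0,T]\times\overline\Omega\times\R),\qquad\partial_uF=0\ \text{ for }|u|\ge M.
\end{gathered}
\end{equation}
Let $g\colon[0,\infty)\to[0,\infty)$ be nondecreasing and continuous on $(0,\infty)$, with $g(0)=0$, and let $\bar s\ge0$. We assume one of the following.
\begin{itemize}
\item[(I)] $\bar s=0$, $g(0^+)>0$, and $g(a+b)<g(a)+g(b)$ for all $a,b>0$.
\item[(II)] $\bar s>0$, and $g$ is concave and not linear on $[0,\bar s]$.
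\item[(III)] $\bar s=0$, $g$ is concave, $g(0^+)=0$, and
\[
\limsup_{s\to0^+}\,g(s)\,|\log s|^{1/300}>0.
\]
Here we also assume $F=0$ and $\sup_t\|\nabla w(t)\|_{L^q}<\infty$ for some $q>2$.
\end{itemize}
Examples are $1+s^\alpha$ for (I), and $s^\alpha$, $1-e^{-s}$, or Dugdale's law $s\wedge1$ with $\bar s>1$ for (II), where $0<\alpha<1$. A density equal to $1/\log|\log s|$ near the origin satisfies (III). The exponent $1/300$ has not been optimized.

Let $\sigma=\lim_{s\to0^+}g(s)/s\in(0,\infty]$. The relaxed elastic density is
\[
W(\xi)=|\xi|^2\quad\text{if }2|\xi|\le\sigma,\qquad W(\xi)=\sigma|\xi|-\sigma^2/4\quad\text{otherwise}.
\]
A \emph{memory} is a Borel function $\psi\ge0$ with $\int\psi<\infty$ that vanishes outside a rectifiable subset of $\Omega\cup\partial_D\Omega$. It is the density of dissipated energy. With $\bar\psi=g(\bar s)$ we set
\begin{equation}\label{Phi}
\Phi(s,\psi)=\begin{cases}g(s)\vee\psi&\text{if }\psi\ge\bar\psi,\\
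(1-\psi/\bar\psi)\,g(s)+(\psi/\bar\psi)\,(g(s)\vee\bar\psi)&\text{if }\psi<\bar\psi.\end{cases}
\end{equation}
This function is nondecreasing in both variables, and $\Phi(s,0)=g(s)$. The total energy is
\[
\E(t,u,\psi)=\int_{\Omega'}W(\nabla u)\,dx+\sigma|\D^cu|(\Omega')+\int_{\Omega'}\Phi(|[u]|,\psi)+\int_\Omega F(t,x,u)\,dx.
\]
If $\sigma=\infty$, as in (I) and (III), then $W=|\cdot|^2$ and functions of finite energy have no Cantor part.

\begin{theorem}[Existence]\label{main}
Assume \eqref{data} and one of {\rm(I)--(III)}. Then there are $u(t)\in\BV_{w(t)}$ and memories $\psi(t)$, $t\in[0,T]$, with the following properties.
\begin{itemize}
\item[(a)] \emph{Initial condition:} $\E(0,u(0),\psi(0))=\E(0,u(0),0)=\min_{\BV_{w(0)}}\E(0,\cdot,0)$.
\item[(b)] \emph{Irreversibility:} $t\mapsto\psi(t)$ is nondecreasing, and $\psi(t)\ge g(|[u(t)]|)$ on $\{|[u(t)]|>\bar s\}$.
\item[(c)] \emph{Global stability:} $\E(t,u(t),\psi(t))\le\E(t,v,\psi(t))$ for all $t$ and all $v\in\BV_{w(t)}$.
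\item[(d)] \emph{Energy balance:} $t\mapsto\E(t,u(t),\psi(t))$ is absolutely continuous, and for a.e.\ $t$ its derivative is
\[
\int_{\Omega'}W'(\nabla u)\cdot\nabla\dot w\,dx+\int_\Omega\big(\partial_uF(t,x,u)\,\dot w+\partial_tF(t,x,u)\big)\,dx.
\]
\end{itemize}
Moreover, for each $t$ there is a countable set $I_t\subset[0,t]$ such that, with $\theta=\sup_{\tau\in I_t}|[u(\tau)]|$,
\begin{equation}\label{maxop}
\psi(t)\le g(\theta),\qquad\psi(t)=g(\theta)\ \text{on }\{\theta>\bar s\},\qquad\psi(t)=0\ \text{on }\{g(\theta)<\bar\psi\}.
\end{equation}
\end{theorem}

\begin{remark}
For $\bar s=0$ we have $\Phi=g\vee\psi$ and $\psi(t)=g(\theta)$. In case (I) the set $K(t)=\{\psi(t)>0\}$ has finite measure, and for $F=0$ the triple $(u,K,\psi)$ is an evolution in the sense of \cite[Theorem 2.1]{CF}.

In case (II), the second line of \eqref{Phi} allows a crack to be recorded on a fraction $\psi/\bar\psi$ of its area. By \eqref{maxop}, this can happen only where $g(\theta)=g(\bar s)$. For strictly increasing $g$, these are the points whose maximal opening is exactly $\bar s$. We do not know whether partial recording can be excluded there.
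\end{remark}

\begin{theorem}[Nonexistence]\label{counter}
For $d=1$ there are data satisfying \eqref{data} and a smooth, increasing, strictly concave $g$ such that no evolution satisfies {\rm(a)--(d)} with $\bar s=0$.
\end{theorem}

For the same $g$ and the same data, Theorem \ref{main} provides an evolution for every $\bar s>0$.

\section{Preliminaries}\label{s3}

We may assume $F\ge0$ and $2M>\bar s$. We set $\Lambda=g(2M)$ and $c_0=g(\bar s^+)$. Truncating $u$ at $\pm M$ does not increase $\E$. Since $g$ is subadditive, $g(s)\ge cs$ on $[0,2M]$, so that $\E$ controls the total variation of truncated functions.

We use the following lower semicontinuity theorem \cite[Theorems 4.7 and 5.4]{AFP}. If $\phi$ is nondecreasing, lower semicontinuous, and subadditive, with $\phi(s)/s\to\sigma$ as $s\to0$, then for open $A$ the functional
\begin{equation}\label{lsc}
u\mapsto\int_AW(\nabla u)\,dx+\sigma|\D^cu|(A)+\int_{A\cap J_u}\phi(|[u]|)
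\end{equation}
is weakly$^*$ sequentially lower semicontinuous on $\BV(A)$. If $\sigma=\infty$, the gradients of a converging sequence of bounded energy converge weakly in $L^2$.

\subsection{Splitting the surface density}
Let $0<\kappa<1$. We say that $(g,\bar s)$ has a \emph{$\kappa$-splitting} if there are $s_0\in[0,(1-\kappa)\bar s]$, $\iota>0$, and a nondecreasing subadditive $g_*\ge0$ on $[0,2M]$ such that
\begin{equation}\label{split}
g_*\le(1-\kappa)g,\qquad g-g_*=\iota\ \text{on }(s_0,2M],\qquad\frac{\iota a}{s_0}\le(g-g_*)(a)\le\iota\ \text{for }0<a\le s_0.
\end{equation}
In this case $c_0\ge\iota\ge\kappa\Lambda$.

\begin{lemma}\label{lsplit}
In cases {\rm(I)} and {\rm(II)}, $(g,\bar s)$ has a $\kappa$-splitting for some $\kappa$. In case {\rm(III)} there are $c>0$ and $\eps_j\to0$ such that $(g,s)$ has a $\kappa_j$-splitting for all $s\in[\eps_j/2,\eps_j]$, where $\kappa_j=c|\log\eps_j|^{-1/300}$.
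\end{lemma}
\begin{proof}
In case (I), $g(a)+g(b)-g(a+b)$ extends to a positive continuous function on the triangle $\{a,b\ge0,\ a+b\le2M\}$. Take its minimum as $\iota$, and let $s_0=0$ and $g_*=(g-\iota)^+$.

For concave $g$ and $s_0>0$, let $\iota=g(s_0)-s_0g'(s_0^+)$. Put $g_*(a)=ag'(s_0^+)$ for $a\le s_0$ and $g_*=g-\iota$ beyond $s_0$. Then $g_*$ is concave, and \eqref{split} holds whenever $\kappa\le\iota/\Lambda$. In case (II) we have $\iota>0$ for some $s_0<\bar s$. In case (III), concavity gives $\iota\ge g(s_0^2)-\Lambda s_0$. We let $s_0^2$ run through a sequence along which the expression in (III) is bounded below, and take $\eps_j=4s_0$.
\end{proof}

\subsection{Blow-up and cell energies}
Let $B$ be the unit ball, $B^+=B\cap\{y_d>0\}$, and let $\Sigma\subset\Omega\cup\partial_D\Omega$ be rectifiable. At $\Hd$-a.e.\ $x\in\Sigma$ we choose coordinates in which the normal is $e_d$, pointing into $\Omega$ if $x\in\partial_D\Omega$. Given a finite measure $\mu$ and $v\in\BV(\Omega')$, the following holds at $\Hd$-a.e.\ $x\in\Sigma$ as $r\to0$ \cite[Chapters 2 and 3]{AFP}. The measures $r^{1-d}\mu(x+r\,\cdot)$ converge to the area measure of $\{y_d=0\}$ times the density of $\mu$ on $\Sigma$ at $x$. The functions $v(x+r\,\cdot)$ converge in $L^1(B)$ to $\bar v=v^-(x)+[v](x)1_{B^+}$.

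We need a rate for the second convergence, compare \cite{BFLM}.

\begin{lemma}\label{lrate}
If $\nabla v\in L^2$, $\D^cv=0$, and $\Hd(J_v)<\infty$, then $(v(x+r\,\cdot)-\bar v)/\sqrt r\to0$ in measure on $B$ for $\Hd$-a.e.\ $x\in\Sigma$.
\end{lemma}
\begin{proof}
Let $Q=B\cap\{\pm y_d>\delta\}$ with $0<\delta\le1/4$, and let $c_r$ be a median of $v$ on $x+rQ$. The blow-ups of the measure $|\nabla v|^2dx+\Hd|_{J_v}$ vanish on $\overline Q$ in the limit. Hence the truncation at $\pm1$ of $(v(x+r\,\cdot)-c_r)/\sqrt r$ has total variation tending to $0$ on $Q$. By Poincar\'e's inequality it tends to $0$ in $L^1(Q)$. Since $Q$ and $Q/2$ overlap, $c_r-c_{r/2}=o(\sqrt r)$. Summing over dyadic radii gives $c_r-v^\pm(x)=o(\sqrt r)$.
\end{proof}

Fix such a point $x$ and radii $r_m\to0$. Put $B^m=B^+$ if $x\in\Omega$, and $B^m=B\cap(\Omega-x)/r_m$ if $x\in\partial_D\Omega$. In the second case, all functions on $B$ that represent displacements are required to vanish outside $B^m$. Every construction below preserves this requirement.

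Let $\A(s)$ consist of the sequences $z=(z^m)\subset\BV(B)$ that converge to $s1_{B^+}$ in $L^1$ and take values in a finite subset of $[0,s]$ independent of $m$. A \emph{cut} is a sequence of sets $X$ with $1_X\in\A(1)$. A \emph{cell memory} is a sequence $\psi=(\psi^m)$ of nonnegative functions on rectifiable subsets of $B$, extended by zero, with bounded integrals.

\emph{We usually drop the index $m$. Integrals and measures then stand for their limits in $m$, while inclusions and pointwise relations hold for each $m$.} With this convention we define
\[
\|\psi\|=\int_B\psi,\qquad\G_\psi(z)=\int_Bg(|[z]|)\vee\psi,\qquad H_\psi(s)=\inf_{\A(s)}\G_\psi.
\]
Every cut satisfies $\Hd(B\cap\partial^*X)\ge\omega$, with equality for $X=(B^m)$. The rescaled energy is
\[
\E^m(y,\psi;A)=\int_Ar_mW(\nabla y/r_m)\,dx+\sigma|\D^cy|(A)+\int_Ag(|[y]|)\vee\psi^m.
\]

\begin{lemma}[Gluing and quantization]\label{lglue}
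Let $s\le2M$, and let $y^m\to s1_{B^+}$ in $L^1(B)$ be uniformly bounded, with $\lim\E^m(y^m,0;B\sm B_\varrho)\le C(1-\varrho)$ for $0\le\varrho<1$. If $g(0^+)>0$, assume that $(y^m-s1_{B^+})/\sqrt{r_m}\to0$ in measure. Let $\psi$ be a cell memory and $h>0$.
\begin{itemize}
\item[(i)] There are $\tilde y^m$, equal to $y^m$ near $\partial B$, with $\lim\E^m(\tilde y^m,\psi;B)\le H_\psi(s)+h$.
\item[(ii)] If the positive values of $\psi$ are bounded away from $0$, there is $z\in\A(s)$ with $|[z]|\le|[y]|+h$ and $\G_\psi(z)\le\lim\E^m(y^m,\psi;B)+h$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Take $z$ almost optimal for $H_\psi(s)$, and put $\bar y=s1_{B^m}$. If $g(0^+)=0$, let $\tau_m=0$. Otherwise choose $\tau_m=o(\sqrt{r_m})$ with $|\{|y^m-\bar y|>\tau_m\}|\to0$. Given $\varrho<1$, Fubini's theorem provides radii $\varrho<\varrho_1<\varrho_2<1$, depending on $m$ but with $\varrho_2-\varrho_1\ge(1-\varrho)/4$, such that
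\[
\int_{\partial B_{\varrho_1}}g(|z^m-\bar y|)+\int_{\partial B_{\varrho_2}}g\big((|y^m-\bar y|-\tau_m)^+\big)\to0.
\]
Let $\tilde y^m=z^m$ in $B_{\varrho_1}$ and $\tilde y^m=y^m$ outside $B_{\varrho_2}$. In the annulus, let $\tilde y^m$ be $\bar y$ plus $\frac{|\cdot|-\varrho_1}{\varrho_2-\varrho_1}$ times the truncation of $y^m-\bar y$ at $\pm\tau_m$. The two spheres contribute $o(1)$. Apart from the integral of $\psi$, the energy outside $\overline{B_{\varrho_1}}$ is at most $C(1-\varrho)+C_\varrho\tau_m^2/r_m+o(1)$. It remains to take $\varrho$ close to $1$.

(ii) We use a coarea argument as in \cite{BDV}. For $s=0$ take $z=0$. Otherwise truncate $y$ to $[0,s]$, let $b=s/N\le h$ with $N\in\mathbb N$, and set $z=b\lfloor y/b+\vartheta\rfloor$ with $\vartheta$ uniformly distributed in $(0,1)$.

Outside $J_y$, the jumps of $z$ have size $b$ and mean area $|\D y|(B\sm J_y)/b$. The number $L=g(b)/b$ is at most $\sigma$, so $L|\xi|\le r_mW(\xi/r_m)+r_mL^2/4$. Thus these jumps cost on average no more than the first two terms of $\E^m$, up to $o(1)$.

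On $J_y$, the jump $|[z]|$ has mean $|[y]|$ and is at most $|[y]|+b$. Where $\psi=0$ and $g$ is concave, the mean cost does not increase, by Jensen's inequality. The remaining points of $J_y$ have bounded total measure. There the cost increases at most by the modulus of continuity of $g|_{(0,2M]}$ at $b$.

Finally, the mean of $\|z-s1_{B^+}\|_{L^1}$ equals $\|y-s1_{B^+}\|_{L^1}$, which tends to $0$. For large $N$ we can therefore choose $\vartheta=\vartheta_m$ with the required properties.
\end{proof}

\section{A barrier for the microscopic crack}\label{s4}

In this section $(g,\bar s)$ has a $\kappa$-splitting, cell memories take values in $\{0\}\cup[c_0,\Lambda]$, and $C$ depends only on $d$ and $\Lambda$.

\subsection{Enclosing the defects}
Fix a cut $X$ and let $S=B\cap\partial^*X$. For a sequence $f$ in $\BV(B)$, with traces $f^\pm$ on $S$, define
\[
\Cp(f)=|\D f|(B\sm S)-(1-\kappa)\int_S(f^++f^-).
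\]
Let $\mathcal N$ be the class of sequences of sets of finite perimeter in $B$ with $|U^m|\to0$, and set
\[
\cp(U)=\inf\{\Cp(1_{U'}):U\subset U'\in\mathcal N\}.
\]
Writing $P$ for the perimeter in $B$, we have
\[
\Cp(1_U)=P(X\cup U)+P(X\sm U)-2P(X)+\kappa\int_S(1_U^++1_U^-).
\]
For $U\in\mathcal N$ the first two perimeters are at least $\omega$. Consequently,
\begin{equation}\label{caplow}
\kappa\,\Hd(S\sm U^{(0)})\le\cp(U)+2(\Hd(S)-\omega).
\end{equation}
Any sequence of sets $Z$ of finite $\Hd$-measure can be covered by a union of small open balls $O\in\mathcal N$ with $P(O)\le C\Hd(Z)$. Since $\Cp(1_{U'\cup O})\le\Cp(1_{U'})+P(O)$, we obtain
\begin{equation}\label{cover}
Z\subset O^{(1)},\qquad\cp(U\cup O)\le\cp(U)+C\Hd(Z).
\end{equation}

\begin{lemma}[Barrier]\label{lbar}
Let $\psi$ be a cell memory, $K=\{\psi>0\}$, $s\le2M$, $z\in\A(s)$, and $f=g(|z-s1_X|)$. Suppose that $U\in\mathcal N$ satisfies $\cp(U)<\infty$ and
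\begin{equation}\label{encl}
K\cap U^{(0)}\subset S,\qquad S\sm\big(K\cup\{|[z]|>s_0\}\big)\subset U^{(1)}.
\end{equation}
Then, for $0<\beta<\Lambda$,
\[
\cp(U\cup\{f>\beta\})\le\cp(U)+\frac{\G_\psi(z)-H_\psi(s)}\beta.
\]
\end{lemma}
\begin{proof}
Let $U\subset U'\in\mathcal N$ with $\Cp(1_{U'})<\infty$. Condition \eqref{encl} also holds for $U'$. Define $\tilde z\in\A(s)$ by $\tilde z=z$ on $U'$ and $\tilde z=s1_X$ elsewhere. We claim that
\begin{equation}\label{key}
\Cp(f\vee\Lambda1_{U'})-\Cp(\Lambda1_{U'})\le\G_\psi(z)-\G_\psi(\tilde z).
\end{equation}
Both sides are surface integrals, and we compare their densities. On $(U')^{(1)}$ both vanish.

At points of $(U')^{(0)}\sm S$ we have $\psi=0$ and $[\tilde z]=0$. The densities are $|[f]|$ and $g(|[z]|)$, and the inequality follows from subadditivity.

At points of $\partial^*U'\sm S$, let $f^{\rm out}$ be the outer trace of $f$. The density on the left is $-f^{\rm out}$. By subadditivity, $g(|[\tilde z]|)\le g(|[z]|)+f^{\rm out}$, so the density on the right is at least $-f^{\rm out}$.

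At points of $S\sm(U')^{(1)}$, either $\psi\ge c_0$ or $|[z]|>s_0$. In both cases \eqref{split} gives $g_*(|[z]|)+\iota\le g(|[z]|)\vee\psi$. Let $\sum'$ denote the sum over those sides of $S$ that are not in $U'$. Then
\[
g(|[\tilde z]|)\le\iota+g_*(|[z]|)+{\sum}'g_*(|z-s1_X|^\pm)\le g(|[z]|)\vee\psi+(1-\kappa){\sum}'f^\pm.
\]
The density on the left of \eqref{key} is $-(1-\kappa)\sum'f^\pm$. This proves \eqref{key}.

The function $f$ takes finitely many values, and $\{f>a\}\in\mathcal N$ for $a>0$. By the coarea formula and \eqref{key},
\begin{align*}
\G_\psi(z)-H_\psi(s)&\ge\int_0^\Lambda\Cp(1_{U'\cup\{f>a\}})\,da-\Lambda\,\Cp(1_{U'})\\
&\ge\beta\cp(U\cup\{f>\beta\})+(\Lambda-\beta)\cp(U)-\Lambda\,\Cp(1_{U'}).
\end{align*}
We conclude by letting $\Cp(1_{U'})\to\cp(U)$.
\end{proof}

\subsection{Almost optimal evolutions in a cell}
Let $0=\psi_0\le\psi_1\le\dots\le\psi_k$ be cell memories. We write $K_i=\{\psi_i>0\}$, $\G_i=\G_{\psi_i}$, $H_i=H_{\psi_i}$, and
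\[
V_i=\inf\{\Hd(B\cap\partial^*X\sm K_i):X\text{ a cut}\}.
\]
It is essential that the next estimate does not depend on $k$.

\begin{proposition}\label{cell}
Let $s_1,\dots,s_k\in[0,2M]$ and $\theta=\max_is_i$. Let $e_i\ge0$ satisfy $\sum_ie_i\le e$, where $0<e\le\kappa^5$. Assume that for all $i\ge1$ and $h>0$ there is $z_i\in\A(s_i)$ with
\begin{align}
&\G_i(z_i)\le H_{i-1}(s_i)+e_i+h,\label{H1}\\
&\{|[z_i]|>\bar s+h\}\subset K_i,\qquad g(|[z_i]|)\le\psi_i+h\ \text{ on }K_i,\label{H2}\\
&\G_i(z_i)\le H_i(s_i)+e\,g\big(\tfrac{s_i-\bar s}4\big)+h\quad\text{if }s_i>\bar s.\label{H3}
\end{align}
Then the following holds with $\delta=C\sqrt{e/\kappa^5}$.
\begin{itemize}
\item[(i)] If $\theta\le\bar s$, then $\|\psi_k\|\le g(\theta)(\omega-V_k)+e$. Moreover, $H_k(s)=\|\psi_k\|+g(s)V_k$ for $s\le\bar s$, and $H_k(s)\le\omega g(s)+\delta$ for $\bar s<s\le2M$.
\item[(ii)] If $\theta>\bar s$, then $\|\psi_k\|\ge\omega g(\theta)-\delta$, and for all $s\le2M$
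\[
H_k(s)-\|\psi_k\|\le\omega\,(g(s)-g(\theta))^++\delta.
\]
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: Openings below the threshold.} For $s\le\bar s$ and $z\in\A(s)$ we have $\G_i(z)=\|\psi_i\|+\int_{B\sm K_i}g(|[z]|)$. The last integral is at least $|\D g(z)|(B\sm K_i)\ge g(s)V_i$, by the coarea formula. Testing with $s1_X$ for cuts $X$, we conclude that $H_i(s)=\|\psi_i\|+g(s)V_i$.

Suppose that $s_1,\dots,s_j\le\bar s$. By \eqref{H1},
\[
\|\psi_i\|-\|\psi_{i-1}\|\le g(s_i)(V_{i-1}-V_i)+e_i\qquad(i\le j).
\]
Since $V_0=\omega$ and $V_i$ is nonincreasing, we get $\|\psi_j\|\le\max_{i\le j}g(s_i)\,(\omega-V_j)+e$. Hence there is a cut $X$, with boundary $S$, such that
\[
c_0\Hd(S)\le\|\psi_j\|+c_0\Hd(S\sm K_j)\le c_0\omega+2e.
\]
For $s>\bar s$ this yields
\begin{equation}\label{pre}
H_j(s)\le\|\psi_j\|+c_0\Hd(S\sm K_j)+(g(s)-c_0)\Hd(S)\le\omega g(s)+2e/\kappa.
\end{equation}
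This proves (i).

From now on $\theta>\bar s$, and $p$ is the first index with $s_p>\bar s$. Set
\[
\beta=\frac{\Lambda\sqrt e}{4\kappa}\le\frac{c_0}4,\qquad\beta_p=\beta\wedge\frac12\,g\Big(\frac{s_p-\bar s}4\Big).
\]
We fix the $z_i$ for some $h<\min\{e/k,\,e\beta_p,\,\beta,\,(s_p-\bar s)/2\}$.

\emph{Step 2: The crack is flat when it is first recorded.} By \eqref{H1} and \eqref{pre}, $\G_p(z_p)\le\omega g(s_p)+4e/\kappa$. Let
\[
\Gamma=K_p\cup\{|[z_p]|>s_0\},\qquad Y=\frac1{s_p}\int_{B\sm\Gamma}|[z_p]|.
\]
We have $\int g_*(|[z_p]|)\ge|\D g_*(z_p)|(B)\ge\omega g_*(s_p)$. The difference $g(|[z_p]|)\vee\psi_p-g_*(|[z_p]|)$ is at least $\iota$ on $\Gamma$. Outside $\Gamma$ it is at least $(1+\kappa)\iota|[z_p]|/s_p$, by \eqref{split} and $s_p\ge(1+\kappa)s_0$. Therefore
\[
\Hd(\Gamma)+(1+\kappa)Y\le\omega+Ce/\kappa^2.
\]
On the other hand, $|\D z_p|(B)\ge\omega s_p$ gives $\omega\le\Hd(\Gamma)+Y$. Thus $Y\le Ce/\kappa^3$. By the coarea formula, some superlevel set $X$ of $z_p$ is a cut whose boundary $S$ satisfies $\Hd(S\sm\Gamma)\le Y$. As $\Hd(S)\ge\omega$, it follows that
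\begin{equation}\label{flat}
\Hd(S)-\omega+\Hd(S\triangle\Gamma)\le Ce/\kappa^3.
\end{equation}
We keep this cut for the rest of the proof, and put $f_i=g(|z_i-s_i1_X|)$.

\emph{Step 3: Most of $S$ is recorded.} Cover $S\triangle\Gamma$ by a set $O$ as in \eqref{cover}. Then \eqref{encl} holds for $\psi_p$, $z_p$, and $O$. By Lemma \ref{lbar} and \eqref{H3}, the set $U=O\cup\{f_p>\beta_p\}$ satisfies $\cp(U)\le C(e/\kappa^3+e/\beta)$.

On $S\cap U^{(0)}$, both traces of $|z_p-s_p1_X|$ are smaller than $(s_p-\bar s)/4$. Hence $|[z_p]|>\bar s+h$ there, and $S\cap U^{(0)}\subset K_p$ by \eqref{H2}. Now \eqref{caplow} and \eqref{flat} bound $\Hd(S\sm K_p)$. Covering this set as well, we find $U_p\supset\{f_p>\beta\}$ with
\begin{equation}\label{start}
S\triangle K_p\subset U_p^{(1)},\qquad\cp(U_p)\le C\Big(\frac e{\kappa^4}+\frac e{\kappa\beta}\Big).
\end{equation}

\emph{Step 4: Propagation.} For $i>p$ we construct $U_i\in\mathcal N$ with
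\begin{equation}\label{ind}
\begin{gathered}
U_i\supset U_{i-1}\cup\{f_i>\beta\},\qquad K_i\cap U_i^{(0)}\subset S,\\
\cp(U_i)\le\cp(U_{i-1})+C(e_i+h)/\beta.
\end{gathered}
\end{equation}
By \eqref{H1}, the nonnegative quantities $\G_{i-1}(z_i)-H_{i-1}(s_i)$ and $\G_i(z_i)-\G_{i-1}(z_i)$ are at most $e_i+h$. Lemma \ref{lbar} applies to $\psi_{i-1}$, $z_i$, and $U_{i-1}$. It shows that $U=U_{i-1}\cup\{f_i>\beta\}$ satisfies $\cp(U)\le\cp(U_{i-1})+(e_i+h)/\beta$.

On $Z=K_i\cap U^{(0)}\sm S$ we have $\psi_{i-1}=0$, $\psi_i\ge c_0$, and $g(|[z_i]|)\le2\beta\le c_0/2$. Thus $c_0\Hd(Z)/2\le\G_i(z_i)-\G_{i-1}(z_i)\le e_i+h$. Covering $Z$ by means of \eqref{cover} gives \eqref{ind}.

\emph{Step 5: Conclusion.} Summing \eqref{ind} and using \eqref{start}, \eqref{flat}, and \eqref{caplow}, we get
\[
\Hd(S\sm U_k^{(0)})\le C\Big(\frac e{\kappa^5}+\frac e{\kappa^2\beta}\Big)\le C\sqrt{e/\kappa^5}.
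\]
Choose $i\ge p$ with $s_i=\theta$. On $S\cap U_k^{(0)}\subset K_p$, \eqref{H2} gives
\[
g(\theta)\le g(|[z_i]|)+f_i^++f_i^-\le\psi_k+3\beta.
\]
Hence $\int_S(g(\theta)-\psi_k)^+\le C\sqrt{e/\kappa^5}$. This bounds $\|\psi_k\|$ from below. Testing $H_k(s)$ with $s1_X$ and using \eqref{flat} gives the other inequality in (ii).
\end{proof}

\section{Proof of the existence result}\label{s5}

We first construct the discrete evolutions and measure how far they are from being optimal over a coarse time step. Subsection \ref{s52} contains the main argument. The two additional estimates needed in case (III) are proved in Subsection \ref{s53}.

\subsection{Discrete evolutions and energy estimates}
For $v\in\BV_0$ let $\J(t,v,\psi)=\E(t,v+w(t),\psi)$. Its time derivative $\Pw(t,v)$ is the expression in (d) for $u=v+w(t)$. Put $\rho(t)=1+\|\dot w(t)\|_{H^1}$. Since $|W'|\le2\sqrt W$, we have $|\Pw|\le C\rho\,(1+\J)$. Since $W'$ is Lipschitz, for a.e.\ $t$
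\begin{equation}\label{taylor}
\J(\tau,v,\psi)-\J(t,v,\psi)=(\tau-t)\Pw(t,v)+o(|\tau-t|),
\end{equation}
uniformly on sets of bounded energy.

Let $t_n^k=kT/n$ and $\psi_n^{-1}=0$. By \eqref{lsc}, $\J(0,\cdot,0)$ has a minimizer $v_n^0=v^0$ in $\BV_0$. For $k\ge1$ let $v_n^k\in\BV_0$ minimize $\J(t_n^k,\cdot,\psi_n^{k-1})$ up to $n^{-2}$. We may assume $|v_n^k+w(t_n^k)|\le M$. For $k\ge0$ set
\[
\psi_n^k=\psi_n^{k-1}\vee\big(g(|[v_n^k]|)\,1_{\{|[v_n^k]|>\bar s\}}\big).
\]
These memories take values in $\{0\}\cup[c_0,\Lambda]$, so $\Phi=g\vee\psi$ for them. Updating the memory does not change the energy of $v_n^k$.

Let $v_n(t)$, $\psi_n(t)$ be the right-continuous piecewise constant interpolants, and $E_n(t)=\J(t,v_n(t),\psi_n(t))$. Testing step $k$ with $v_n^{k-1}$ and using Gronwall's lemma, we find that $E_n$ is bounded. For $\tau\le t$ we also obtain
\begin{align}
E_n(t)&\le E_n(\tau)+\int_\tau^t\Pw(t',v_n(t'))\,dt'+o(1),\label{up}\\
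E_n(t)&\le\J(t,v,\psi_n(t))+o(1)\qquad\text{for all }v\in\BV_0,\label{stab}
\end{align}
where $o(1)\to0$ uniformly as $n\to\infty$. Testing \eqref{stab} at time $\tau$ with $v_n(t)$ gives
\begin{equation}\label{low}
E_n(t)\ge E_n(\tau)+\int_\tau^t\Pw(t',v_n(t))\,dt'-o(1).
\end{equation}
Thus a subsequence of $E_n$ converges uniformly to an absolutely continuous function $E$.

Let $p_n(t)=\Pw(t,v_n(t))$. In the sense of ordinary limits, \eqref{low} and \eqref{taylor} give $\limsup_np_n\le E'$ a.e., while \eqref{up} gives $\liminf_n\int_0^Tp_n\,dt\ge\int_0^TE'\,dt$. Since $|p_n|\le C\rho$, a further subsequence satisfies
\begin{equation}\label{power}
p_n\to E'\qquad\text{in }L^1(0,T)\text{ and a.e.}
\end{equation}
We relabel this subsequence and return to limits along the ultrafilter. The \emph{error of the time step} $(\tau,t)$ is
\begin{equation}\label{err}
e(\tau,t)=E(t)-E(\tau)-\lim_n\int_\tau^t\Pw(t',v_n(t))\,dt'.
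\end{equation}
We have $0\le e(\tau,t)\le C\int_\tau^t\rho\,dt'$. By \eqref{taylor} and \eqref{power}, $e(\tau,t)=o(t-\tau)$ as $\tau\uparrow t$ for a.e.\ $t$. Vitali's covering theorem shows that \emph{every finite subset of $[0,T]$ is contained in a partition whose errors have an arbitrarily small sum}. We let each partition start with a fictitious node $0^-$, where $\psi_n(0^-)=0$ and $e(0^-,0)=0$.

For every $t$, let $v(t)=\lim_nv_n(t)$ in $L^1$ and $u(t)=v(t)+w(t)$. By \eqref{lsc}, $\J(t,v(t),0)<\infty$. The \emph{stored energy} of $v$, relative to a discrete memory $\psi$, is the measure
\begin{equation}\label{stored}
W(\nabla v+\nabla w(t))\,dx+\sigma|\D^cv|+(g(|[v]|)-\psi)^+\,\Hd.
\end{equation}
Let $\eta(t)$ be the weak$^*$ limit on $\overline{\Omega'}$ of these measures for $(v_n(t),\psi_n(t))$. Let $\mu(t)$ and $\chi_\eps(t)$ be the limits of $\psi_n(t)\Hd$ and of $\psi_n(t)1_{\{\psi_n(t)<g(\eps)\}}\Hd$, respectively.

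\begin{proposition}\label{small}
In case {\rm(III)} the following holds.
\begin{itemize}
\item[(i)] If $\int\rho\,dt\le k^{-1}\int_0^T\rho\,dt$ on each interval of a partition, then the sum of its errors is at most $Ck^{-1/2}$.
\item[(ii)] For small $\eps$ and all $t$ we have $\chi_\eps(t)(\overline{\Omega'})\le C|\log\eps|^{-1/9}g(\eps)^{-1/3}$.
\end{itemize}
\end{proposition}

\subsection{Proof of Theorem \ref{main}}\label{s52}
In Steps 1--3 we localize the errors and pass to cell problems. Step 4 identifies the memory by means of Proposition \ref{cell}. Steps 5 and 6 prove stability and energy convergence.

\emph{Step 1: Partitions.} Fix $t_*\in[0,T]$. In cases (I) and (II), choose nested partitions $P_j\ni t_*$ whose errors sum to at most $2^{-j}$.

In case (III), pass to a subsequence in Lemma \ref{lsplit} such that $\sum_j\sqrt{\kappa_j}<\infty$ and $\kappa_{j+1}\le\kappa_j/2$. By Proposition \ref{small} there are nested partitions $P_j\ni t_*$, with $k_j$ nodes, such that
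\begin{equation}\label{rates}
k_j\le C\kappa_j^{-11},\qquad\sum_{P_j}e(t_{i-1},t_i)\le C\kappa_j^{11/2},\qquad\chi_{\eps_j}(t)(\overline{\Omega'})\le C\kappa_j^{33}.
\end{equation}
In all cases, let $I=\bigcup_jP_j$, and let $\Sigma\subset\Omega\cup\partial_D\Omega$ be any rectifiable set containing $J_{v(t)}$ for all $t\in I$. We write $\mu_t$, $\eta_t$, $\chi_{j,t}$ for the densities of $\mu(t)$, $\eta(t)$, $\chi_{\eps_j}(t)$ on $\Sigma$. We also set
\[
s_t=|[v(t)]|,\qquad\theta_t=\sup\{s_\tau:\tau\in I,\ \tau\le t\}.
\]

\emph{Step 2: Localization of the errors.} For $\tau\le t$ and open $A\subset\Omega'$, let
\[
\Xi^n_{\tau,t}(A)=\sup_v\Big\{E_n(t)-\J\big(t,v,\psi_n(\tau)1_A+\psi_n(t)1_{\Omega'\sm A}\big)\Big\},
\]
where $v\in\BV_0$ equals $v_n(t)$ outside a compact subset of $A$. The limit $\Xi_{\tau,t}=\lim_n\Xi^n_{\tau,t}$ is nonnegative, increasing, and superadditive on disjoint sets.

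Only competitors of bounded energy matter in the supremum. By \eqref{stab} at time $\tau$, their energy is at least $E_n(\tau)+\int_\tau^t\Pw(t',v)\,dt'-o(1)$. Hence
\begin{equation}\label{Xi}
\Xi_{\tau,t}(A)\le e(\tau,t)+C\int_\tau^t\big(\|\dot w\|_{H^1(A)}+|A|\big)\,dt'.
\end{equation}
The function $e_{\tau,t}(x)=\limsup_{r\to0}r^{1-d}\,\Xi_{\tau,t}(B_r(x))$ is Borel, by monotonicity, and satisfies
\begin{equation}\label{dens}
\int_\Sigma e_{\tau,t}\le\omega\,e(\tau,t),\qquad e_{t,t}=0.
\end{equation}
To see this, take finitely many disjoint compact subsets of $\Sigma$ of finite measure, on each of which $e_{\tau,t}$ exceeds a constant. By the Vitali--Besicovitch theorem, cover almost all of each set by small disjoint balls on which $r^{1-d}\Xi_{\tau,t}$ exceeds that constant. Then apply superadditivity and \eqref{Xi}. The integral in \eqref{Xi} is negligible, because the total volume of the balls is arbitrarily small.

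\emph{Step 3: Cell problems.} Fix $x\in\Sigma$ at which the blow-up statements of Section \ref{s3} hold for the countably many measures and functions above, and at which $\int_{B_r(x)}|\nabla w(t)|^2\,dx=o(r^{d-1})$ for $t\in I$. If $g(0^+)>0$, we include the conclusion of Lemma \ref{lrate}. This excludes only an $\Hd$-null set.

Let $r_m\to0$. For each $m$ choose $n_m$ such that, after rescaling by $r_m$, the first $m$ of the objects
\[
v_{n_m}(t),\qquad\text{the measures defining }\eta(t),\ \mu(t),\ \chi_{\eps_j}(t),\qquad\Xi^{n_m}_{\tau,t}(B_{r_m}(x))
\]
are within $r_m$ of their limits in $n$. Here we use the $L^1$-distance for functions and a metric for local weak$^*$ convergence for measures. For each $m$, almost all $n$ are admissible.

For $t\in I$ define the cell memory $\psi_t^m=\psi_{n_m}(t)(x+r_m\,\cdot)$ and
\[
y_t^m=\pm\big(v_{n_m}(t)(x+r_m\,\cdot)-v(t)^-(x)\big),
\]
with the sign chosen so that $y_t^m\to s_t1_{B^+}$. Since $\sqrt W$ is $1$-Lipschitz, $\nabla w(t)$ does not contribute to the rescaled energies, and neither does $F$. Thus $y_t$ satisfies the assumptions of Lemma \ref{lglue}, and
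\[
\|\psi_t\|=\omega\mu_t,\qquad G_t:=\lim\E^m(y_t^m,\psi_t;B)=\omega(\eta_t+\mu_t).
\]
Using the functions of Lemma \ref{lglue}(i) as competitors in $\Xi^{n_m}_{\tau,t}$, we obtain
\begin{equation}\label{G}
G_t\le H_{\psi_\tau}(s_t)+e_{\tau,t}(x)\qquad\text{for }\tau\le t\text{ in }I.
\end{equation}

Fix $t\in I$. For large $j$, let $0^-=t_0<t_1<\dots<t_k=t$ be the nodes of $P_j$ up to $t$. We check the assumptions of Proposition \ref{cell} for the openings $s_{t_i}$.

In cases (I) and (II), we use the memories $\psi_{t_i}$ and the errors $e_i=e_{t_{i-1},t_i}(x)$. Lemma \ref{lglue}(ii) provides $z_i$ with $\G_i(z_i)\le G_{t_i}+h$. Then \eqref{H1} and \eqref{H3} follow from \eqref{G} with $\tau=t_{i-1}$ and $\tau=t_i$. By construction, $\{|[y_{t_i}]|>\bar s\}\subset K_i$ and $g(|[y_{t_i}]|)\le\psi_{t_i}$ on $K_i$. This gives \eqref{H2} if the quantization is fine enough. By \eqref{dens}, for a.e.\ $x$ we can let $e\to0$ as $j\to\infty$.

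In case (III), we introduce an artificial threshold. Divide $(\eps_j/2,\eps_j]$ into $k_j+1$ equal half-open intervals. One of them contains no $s_{t_i}$, and we let $\bar s_j$ be its left endpoint. By concavity,
\[
g\Big(\frac{s_{t_i}-\bar s_j}4\Big)\ge\frac{g(\eps_j)}{8(k_j+1)}\ge\frac{\kappa_j\Lambda}{8(k_j+1)}\qquad\text{whenever }s_{t_i}>\bar s_j.
\]
We use the threshold $\bar s_j$ and the memories $\hat\psi_i=\psi_{t_i}1_{\{\psi_{t_i}\ge g(\bar s_j)\}}$. Passing from $\psi_{t_i}$ to $\hat\psi_i$ lowers the cell energies by at most $\omega\chi_{j,t_i}(x)$. The preceding argument therefore gives \eqref{H1}--\eqref{H3} with $e_i=e_{t_{i-1},t_i}(x)+\omega\chi_{j,t_{i-1}}(x)$ and
\[
e=\kappa_j^6+\sum_ie_{t_{i-1},t_i}(x)+Ck_j\kappa_j^{-1}\sum_i\chi_{j,t_i}(x).
\]
By \eqref{dens} and \eqref{rates}, the last two terms have integral at most $C(\kappa_j^{11/2}+\kappa_j^{10})$ over $\Sigma$. Hence $e/\kappa_j^5\to0$ for a.e.\ $x$.

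\emph{Step 4: The limit memory.} For $t\in I$ define on $\Sigma$
\[
\psi(t)=g(\theta_t)\quad\text{where }\theta_t>\bar s,\qquad\psi(t)=\mu_t\quad\text{where }\theta_t\le\bar s,
\]
and let $\psi(t)=0$ outside $\Sigma$. We claim that at a.e.\ $x\in\Sigma$ the relations \eqref{maxop} hold with $\theta=\theta_t$, and that, for every choice of $r_m,n_m$ as in Step 3,
\begin{gather}
\psi(t)\le\mu_t,\qquad\Phi(s_t,\psi(t))-\psi(t)\le\eta_t,\label{id1}\\
H_{\psi_t}(s)-\|\psi_t\|\le\omega\big(\Phi(s,\psi(t))-\psi(t)\big)\qquad(0\le s\le2M).\label{id2}
\end{gather}

If $\theta_t>\bar s$, then $\Phi(s,\psi(t))-\psi(t)=(g(s)-g(\theta_t))^+$, and the claim follows from Proposition \ref{cell}(ii) as $j\to\infty$. In case (III) we use that $\bar s_j\to0$ and that $H_\psi-\|\psi\|$ is nonincreasing in $\psi$.

If $\theta_t=\bar s=0$, Proposition \ref{cell}(i) gives $\mu_t=0$, since $\chi_{j,t}(x)\to0$ in case (III). Then \eqref{id2} follows by testing with $s1_{B^m}$.

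It remains to consider case (II) with $\theta_t\le\bar s$. Let $V$ be the quantity $V_k$ for the memory $\psi_t$. Every cut has area at least $\omega$, and $\psi_t\ge\bar\psi$ where it is positive. Together with Proposition \ref{cell}(i), this gives
\[
\bar\psi\,(\omega-V)\le\omega\mu_t\le g(\theta_t)(\omega-V).
\]
Hence $\psi(t)=\bar\psi(1-V/\omega)$, and this vanishes if $g(\theta_t)<\bar\psi$. Comparing Proposition \ref{cell}(i) with \eqref{Phi}, we get $H_{\psi_t}(s)\le\omega\Phi(s,\psi(t))$, with equality for $s\le\bar s$. Since $H_{\psi_t}(s_t)\le G_t$ by Lemma \ref{lglue}(ii), the claim follows.

In particular, $\psi(t)$ is nondecreasing in $t\in I$. It vanishes where $\theta_t=0$, so it does not depend on the choice of $\Sigma$. By \eqref{id1}, the defect
\[
\Delta(t)=\mu(t)(\overline{\Omega'})-\int\psi(t)
\]
is nonnegative.

\emph{Step 5: Jump transfer.} We show that for $t\in I$ and $v\in\BV_0$
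\begin{equation}\label{transfer}
E(t)\le\J(t,v,\psi(t))+\Delta(t).
\end{equation}
We may assume that $v$ has finite energy, that $|v+w(t)|\le M$, and that $J_v\subset\Sigma$. Let $\delta>0$.

For a.e.\ $x\in J_v$, all small $r$, and almost all $n$, the function $v$ can be modified within $\BV_0$ on a compact subset of $B_r(x)$ so that its stored energy in $B_r(x)$, relative to $\psi_n(t)$, is at most
\[
\int_{J_v\cap B_r(x)}\big(\Phi(|[v]|,\psi(t))-\psi(t)+\delta g(|[v]|)\big).
\]
Indeed, otherwise we could choose $r_m$ and $n_m$ in Step 3 such that the statement fails for every $m$. This would contradict \eqref{id2} and Lemma \ref{lglue}(i), applied to the blow-ups of $v$.

Choose finitely many such balls, pairwise disjoint and of total volume at most $\delta$, such that the integral of $g(|[v]|)$ over the uncovered part of $J_v$ is at most $\delta$. Modify $v$ in each of them. The term with $F$ changes by at most $C\delta$. Inserting the resulting function in \eqref{stab}, taking the limit in $n$, and letting $\delta\to0$, we obtain \eqref{transfer}.

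\emph{Step 6: Energy convergence and conclusion.} For $t\in I$ and all $\tau\in[0,T]$ we claim that
\begin{equation}\label{liminf}
\lim_n\J(\tau,v_n(t),\psi_n(t))\ge\J(\tau,v(t),\psi(t))+\Delta(t).
\end{equation}
Let $\eta'$ be the limit of the measures \eqref{stored} for $(v_n(t),\psi_n(t))$, with $w(\tau)$ in place of $w(t)$. The difference $\eta'-\eta(t)$ is absolutely continuous, so $\eta'$ has density $\eta_t$ on $\Sigma$. Moreover,
\[
\eta'\ge W(\nabla v(t)+\nabla w(\tau))\,dx+\sigma|\D^cv(t)|.
\]
For $\sigma=\infty$ this follows from the weak convergence of the gradients. For $\sigma<\infty$ we are in case (II). We then apply \eqref{lsc} with $\phi=g\wedge\delta\le(g-\psi_n)^++\psi_n\wedge\delta$, observe that $\int\psi_n\wedge\delta\le C\delta/c_0$, and let $\delta\to0$. This lower bound does not charge $\Sigma$, so it can be added to the one in \eqref{id1}. This proves \eqref{liminf}.

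By \eqref{liminf} with $\tau=t$ and \eqref{transfer}, we have $E(t)=\J(t,v(t),\psi(t))+\Delta(t)$, and (c) holds at time $t$. For $\tau<t$ in $I$, we combine \eqref{transfer} at time $\tau$, the monotonicity of $\psi$, \eqref{liminf}, and \eqref{err}:
\[
E(\tau)-\Delta(\tau)\le\J(\tau,v(t),\psi(t))\le E(\tau)+e(\tau,t)-\Delta(t).
\]
Thus $\Delta(t)-\Delta(\tau)\le e(\tau,t)$. Also $E(0)=\J(0,v^0,0)\le\J(0,v^0,\psi(0))$, which gives $\Delta(0)=0$ and (a). Summing over $P_j$ and letting $j\to\infty$, we find $\Delta=0$ on $I$.

It follows that $\mu(t_*)=\psi(t_*)\Hd$. In particular, $\psi(t_*)$ does not depend on the partitions. As $t_*$ was arbitrary, $\psi$ is now defined on $[0,T]$. It is nondecreasing because $\mu$ is. Properties (b), (c), and \eqref{maxop} hold at every time, and $E(t)=\E(t,u(t),\psi(t))$.

Finally, \eqref{liminf} is an equality for $\tau=t$. For a.e.\ $t$, both sides are differentiable at $\tau=t$ by \eqref{taylor}, so their derivatives agree. By \eqref{power} this means $E'(t)=\Pw(t,v(t))$, which is (d).\qed

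\subsection{Small openings}\label{s53}
We now prove Proposition \ref{small}. Recall that in case (III) we have $W=|\cdot|^2$, $F=0$, and $g(|[v_n(t)]|)\le\psi_n(t)$. The following lemma removes the jumps below a given size.

\begin{lemma}\label{remove}
Let $v=v_n(t)$, let $\eps$ be small, and set $R=|\log\eps|^{-1/3}/g(\eps)$. There are $\tilde v\in\BV_0$ without Cantor part and an open set $A$ such that $\tilde v=v$ a.e.\ outside $A$ and
\[
\int_A|\nabla\tilde v+\nabla w(t)|^2\,dx+\int_{\{|[v]|\le\eps\}}g(|[\tilde v]|)+\int_{\{|[v]|>\eps\}}\big(g(|[\tilde v]|)-g(|[v]|)\big)^+\le CR.
\]
\end{lemma}
\begin{proof}
Let $N=|\log\eps|$ and $\delta=N^{-1/3}$. Choose $h$ uniformly among the numbers $2^l\eps\in[\eps,\sqrt\eps]$, of which there are at least $cN$. Then choose $\vartheta$ uniformly in $(0,h)$. We denote averages by $\mathbb E$. Put
\[
\lambda=\delta/h,\qquad\mathfrak m=|\nabla v|\,dx+(|[v]|\wedge h)\,\Hd,\qquad A=\{\mathcal M\mathfrak m>\lambda\}\cap\Omega',
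\]
where $\mathcal M$ is the maximal operator.

The folding map $\zeta(a)=\operatorname{dist}(a-\vartheta,2h\mathbb Z)$ is an isometry of each interval $I_l=\vartheta+[lh,(l+1)h]$ onto $[0,h]$, and $|\D\zeta(v)|\le\mathfrak m$. We apply the Lipschitz truncation \cite{AF} to $\zeta(v)$. By Poincar\'e's inequality on dyadic balls, the precise representative of $\zeta(v)$ is $C\lambda$-Lipschitz on $\Omega'\sm A$. Since $\Omega'\sm\overline\Omega$ is Lipschitz, the same argument gives $|\zeta(v)-\zeta(0)|\le C\lambda\operatorname{dist}(\cdot,\Omega'\sm\overline\Omega)$ on $\Omega'\sm A$. Hence there is a $C\lambda$-Lipschitz function $L\colon\Omega'\to[0,h]$ that equals $\zeta(v)$ on $\Omega'\sm A$ and on $\Omega'\sm\overline\Omega$. We unfold it by setting
\[
\tilde v=(\zeta|_{I_l})^{-1}(L)\qquad\text{on }\{v\in I_l\}.
\]
For a.e.\ $\vartheta$ this defines $\tilde v\in\BV_0$ with $|\tilde v-v|\le h$ and $|\nabla\tilde v|\le C\lambda$. It equals $v$ outside $A$, and it jumps only on the sets $A\cap\partial^*\{v>\vartheta+lh\}$.

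Summing a geometric series, we find for each $c>0$
\begin{equation}\label{pigeon}
\mathbb E\Big[c\lambda\int_{\{|\nabla v|>c\lambda\}}|\nabla v|\,dx\Big]\le\frac CN\int_{\Omega'}|\nabla v|^2\,dx\le\frac CN.
\end{equation}
Concavity gives $a\wedge h\le hg(a)/g(\eps)$. By the weak-type estimate for $\mathcal M$,
\[
\mathbb E\big[\lambda^2|A|\big]\le C\,\mathbb E\Big[\lambda\int_{\{|\nabla v|>\lambda/2\}}|\nabla v|\,dx+\lambda\int|[v]|\wedge h\Big]\le\frac CN+\frac{C\delta}{g(\eps)}\le CR.
\]
Also $|A|\le C/\lambda\le C\sqrt\eps/\delta$, so that $\int_A|\nabla w(t)|^2\,dx\le C|A|^{1-2/q}\le CR$. This bounds the mean of the bulk term.

By the coarea formula and \eqref{pigeon} with $c=\delta$,
\[
\mathbb E\big[\Hd(J_{\tilde v}\sm J_v)\big]\le\mathbb E\Big[\frac1h\int_A|\nabla v|\,dx\Big]\le\mathbb E\Big[\lambda^2|A|+\frac\lambda\delta\int_{\{|\nabla v|>\delta\lambda\}}|\nabla v|\,dx\Big]\le CR+\frac C{\delta^2N}.
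\]
The last term is $C\delta\le CR$, and these new jumps cost at most $g(2h)\le\Lambda$ per unit area.

Finally, consider a point of $J_v$ with $a=|[v]|$. If $h\ge a$, then $\tilde v$ jumps there with probability at most $a/h$, at a cost of at most $\Lambda$. If $h<a$, then $a>\eps$ and the cost is at most $g(a+2h)-g(a)\le2hg(a)/a$. Averaging over $h$, the mean cost is at most
\[
\frac CN\Big(\frac a{a\vee\eps}+g(a)\Big)\le\frac{Cg(a)}{Ng(\eps)}.
\]
Its integral over $J_v$ is at most $CR$. Hence some choice of $h$ and $\vartheta$ satisfies the assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
(i) Let $\tau\le t'\le t$. The midpoint $v$ of $v_n(t')$ and $v_n(t)$ satisfies $g(|[v]|)\le\psi_n(t)$. By \eqref{stab} and the parallelogram law,
\begin{align*}
\tfrac12\|\nabla v_n(t')-\nabla v_n(t)\|_2^2&\le\|\nabla v_n(t')+\nabla w(t)\|_2^2-\|\nabla v_n(t)+\nabla w(t)\|_2^2+o(1)\\
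&\le C\int_\tau^t\rho\,ds+\int\big(\psi_n(t)-\psi_n(\tau)\big)+o(1),
\end{align*}
where we used \eqref{low} in the second line. By \eqref{power} and \eqref{err},
\[
e(\tau,t)\le C\int_\tau^t\rho\,ds\,\Big(\int_\tau^t\rho\,ds+(\mu(t)-\mu(\tau))(\overline{\Omega'})\Big)^{1/2}.
\]
The Cauchy--Schwarz inequality gives (i).

(ii) Fix $\bar t$ and let $Z=\{\psi_n(\bar t)<g(\eps)\}$. For $\tau<t\le\bar t$, apply Lemma \ref{remove} to $v=v_n(t)$. We may assume $R\le1$, since otherwise (ii) is trivial. As $|[v]|\le\eps$ on $Z$,
\[
\J(t,\tilde v,\psi_n(\tau))\le E_n(t)-\int_A|\nabla v+\nabla w(t)|^2\,dx-\int_Z\big(\psi_n(t)-\psi_n(\tau)\big)+CR.
\]
By \eqref{stab}, the left-hand side is at least $E_n(\tau)+\int_\tau^t\Pw(t',\tilde v)\,dt'-o(1)$. Put $b=\nabla w(t)-\nabla w(\tau)$. By Young's inequality,
\[
\int_\tau^t\big(\Pw(t',\tilde v)-\Pw(t',v)\big)\,dt'=2\int_A(\nabla\tilde v-\nabla v)\cdot b\,dx\ge-\int_A|\nabla v+\nabla w(t)|^2\,dx-CR-2\|b\|_2^2.
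\]
The two integrals over $A$ cancel, and we obtain
\[
\lim_n\int_Z\big(\psi_n(t)-\psi_n(\tau)\big)\le e(\tau,t)+2\|b\|_2^2+CR.
\]
This includes the initial step $(0^-,0)$, for which $b=0$. Summing over a partition of $[0,\bar t]$ into $k$ intervals as in (i) gives $\chi_\eps(\bar t)(\overline{\Omega'})\le C(k^{-1/2}+kR)$. The choice $k=\lceil R^{-2/3}\rceil$ proves (ii).
\end{proof}

\section{Proof of the nonexistence result}\label{s6}

We design a load for which the point of maximal stress moves along the bar faster than any crack can follow by opening.

\begin{proof}[Proof of Theorem \ref{counter}]
Let $\Omega=(-1,1)$, $\Omega'=(-2,2)$, $M=5$, $T=1/200$, and let $\eps>0$ be small. Choose $g$ smooth, increasing, and strictly concave, with $g(s)=2s-\eps s^4$ on $[0,10]$. Thus $\sigma=2$. Put
\[
q(t,x)=\eps(x-t)^2,\qquad\ell(t)=t+\int_\Omega(1-q(t,x))\,dx,\qquad F=-2\,\partial_xq(t,x)\,b(u),
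\]
where $b$ is smooth, $b(u)=u$ for $|u|\le4$, and $b'(u)=0$ for $|u|\ge5$. Let $w(t)$ be $0$ on $(-2,-1]$, equal to $\ell(t)$ on $[1,2)$, and affine in between. Suppose that $(u,\psi)$ satisfies (a)--(d) with $\bar s=0$.

\emph{Step 1: Structure of the stable states.} By (a) and (d), the energy is at most $2+2T+O(\eps)$. Since $W(\xi)\ge2|\xi|-1$, we get $|\D u|(\Omega')<3$ and $|\D^su|(\Omega')\le1.1$. Thus $|u|<3$ and $\int_\Omega u'\,dx>0.8$. For functions with values in $[-4,4]$ we have
\[
\int_\Omega F\,dx=2\int_{[-1,1]}q\,d\D u-2q(t,1)\ell(t).
\]
Smooth variations in (c) show that $W'(u')=2(c-q)$ in $\Omega$ for some constant $c=c(t)$. As $|W'|\le2$, we have $c\le1$, and the lower bound on $\int_\Omega u'\,dx$ gives $c\ge0.4$. Hence $0<c-q\le1$ on $[-1,1]$, with equality possible only at $x=t$, and $u'=c-q$ a.e.\ in $\Omega$.

Now add a small positive multiple of a singular measure $\pi$ on $[-1,1]$ to $\D u$, and compensate by a constant in $u'$. The terms with $W$ and $F$ change at the rate $-2\int(c-q)\,d\pi$. Taking $\pi=-\D^cu$ shows that $\D^cu=0$. Taking $\pi=\delta_x$ excludes both $[u](x)<0$ and $g(|[u](x)|)<\psi(t,x)$. By (b), the jumps $j_x(t)=[u(t)](x)\ge0$ satisfy $\psi(t,x)=g(j_x(t))$, and so they are nondecreasing in $t$. With $p=\sum_xj_x$, the boundary condition gives
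\[
c=1-(p-t)/2,\qquad p\ge t.
\]

\emph{Step 2: The energy balance.} Let $a(t)=2+2t-\int_\Omega q^2\,dx-2q(t,1)\ell(t)$. By Step 1, the energy and the expression in (d) are, respectively,
\[
a+\tfrac12(p-t)^2+2\sum_xq\,j_x-\eps\sum_xj_x^4,\qquad a'-(p-t)+2\sum_x\partial_tq\,j_x.
\]
Comparing with the uncracked state $u'=1-q$ in (a), we see that the initial energy is at most $a(0)$. We integrate (d), use $p\ge t$, and integrate by parts in time. This gives
\begin{equation}\label{bal}
\tfrac12(p(t)-t)^2+2\eps\sum_x\int_{[0,t]}(x-\tau)^2\,dj_x(\tau)\le\eps\sum_xj_x(t)^4,
\end{equation}
where $j_x(0)$ is counted as an atom of $dj_x$ at time $0$.

Since $p\le1.1$, we have $(p-t)^2\le2\eps p^4\le p^2/4$, and hence $p\le2t$. Let $j=\max_xj_x(T)$, attained at $x_0$. Then $0<j\le2T$, because $T\le p(T)\le2T$. The right-hand side of \eqref{bal} is at most $2\eps Tj^3$. Therefore $0\le p(t)-t\le j/4$ for all $t$.

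It follows that $p$, and with it $j_{x_0}$, increases by at most $j/2$ during the times $\tau$ with $|\tau-x_0|\le j/8$. So at least half of the mass of $dj_{x_0}$ lies outside this interval. Now \eqref{bal} at $t=T$ yields $\eps j^3/64\le2\eps Tj^3=\eps j^3/100$, a contradiction.
\end{proof}

\end{document}
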